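\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\TT}{\mathbb T}\newcommand{\PP}{\mathbf P}\newcommand{\BB}{\mathcal B}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\en}{energy}\DeclareMathOperator{\sgn}{sgn}
\newtheorem{mt}{Main Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}

\begin{document}
\title[Fourier series along arbitrary subsequences]{The pointwise convergence of Fourier series\\ along arbitrary subsequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every infinite set $\Lambda\subseteq\N$ we determine, up to a square and lower order factors, the integrability needed for the partial Fourier sums $S_nf$, $n\in\Lambda$, to converge almost everywhere. The governing quantity is the number of points of $\Lambda$ near a Hilbert cube of given dimension. If $\Lambda$ contains no approximate cube of dimension $s$, convergence holds in $L(\log L)^{a}$ for every $a>1-\frac1{s-1}$. For $s=3$ the exponent $\frac12$ is sharp, and each number in $[0,\frac12]$ is the exact critical exponent of such a set. If $\Lambda$ contains approximate cubes of all dimensions, convergence fails for every $a<\frac12$.
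\end{abstract}
\maketitle

\section{Introduction}

\subsection{Historical background}
By the theorems of Carleson \cite{Ca} and Hunt \cite{Hu}, the Fourier series of $f\in L^p(\TT)$ converges almost everywhere if $p>1$. Kolmogorov's example shows that this fails for $p=1$. Antonov \cite{An} proved convergence in $L\log L\log\log\log L$, and a recent preprint \cite{OA} obtains it in $L\log L$. Konyagin \cite{Ko1} found divergent series in $L\varphi(L)$ whenever $\varphi(u)=o(\sqrt{\log u/\log\log u})$. Gabdullin \cite{Ga} has just extended this to $\varphi(u)=o(\sqrt{\log u})$.

Much less integrability is needed along a lacunary sequence. After work of Do and Lacey \cite{DL} on Walsh series, Lie \cite{L1} and Di Plinio \cite{DP} proved convergence in $L\log\log L\log\log\log\log L$. Lie \cite{L2} then showed that this space is essentially optimal for the lacunary Carleson operator. For an arbitrary subsequence, Konyagin \cite{Ko2} proved divergence when $\varphi(u)=o(\log\log u)$.

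For a general subsequence, these results place the threshold $\varphi$ between $\log\log u$ and $\log u$, an exponentially wide range.

\subsection{Formulation of the problem}
We write $\TT=\R/\Z$ and $e(t)=e^{2\pi it}$. Logarithms are to base $2$, and functions are complex valued. Throughout, $\Lambda\subseteq\N$ is infinite and $S^*_\Lambda f=\sup_{n\in\Lambda}|S_nf|$.

\begin{dfn}
The class $L\varphi(L)$ is a \emph{convergence class} for $\Lambda$ if $S_nf\to f$ almost everywhere along $\Lambda$ whenever $\int|f|\varphi(|f|)<\infty$. The \emph{critical exponent} $\alpha(\Lambda)$ is the infimum of those $a\ge0$ for which $L(\log L)^a$ is a convergence class. We also set
\[
\kappa_\Lambda(d)=\sup\bigl\{\|S^*_\Lambda f\|_{1,\infty}:\ \|f\|_1\le1,\ \|f\|_\infty\le2^d\bigr\}.
\]
\end{dfn}

Open Problems A and B of \cite{L2} concern the two extreme cases of the following question.

\medskip
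\noindent\textbf{Main Question.} \emph{Which property of $\Lambda$ determines its convergence classes?}
\medskip

Our answer is in terms of additive structure. A \emph{cube of dimension $d$} is a set
\[
Q=\{\theta_0+\epsilon_1\theta_1+\dots+\epsilon_d\theta_d:\ \epsilon\in\{0,1\}^d\},\qquad\theta_i\in\R .
\]

\begin{dfn}
For an infinite set $\Gamma\subseteq\R$, the \emph{mesh function} $m_\Gamma(d)$ is the largest size of a set $A\subset\Gamma$ such that, for some $\delta>0$ and some cube $Q$ of dimension $d$,
\begin{equation}\label{mesh}
A\text{ is $\delta$-separated and }A\subset Q+[-\delta,\delta].
\end{equation}
We put
\[
h_\Gamma(d)=\log m_\Gamma(d),\qquad H_\Gamma(d)=\sum_{j\ge0}2^{-j}\min\{d,h_\Gamma(2^jd)\}.
\]
\end{dfn}

This is a scale-free variant of the count in the mesh condition for Sidon sets \cite{Kah}. It is unchanged by affine maps of $\R$, and $d+1\le m_\Gamma(d)\le3\cdot2^d$. The function $H_\Gamma$ only regularizes $h_\Gamma$: a bound $h_\Gamma(d)\lesssim d^a(\log d)^b$ with $0\le a<1$, $b\ge0$ implies the same bound for $H_\Gamma$, and always $H_\Gamma(d)\le2d$.

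\subsection{Main results}

\begin{mt}\label{mt1}
There are absolute constants $c,C>0$ such that the following hold for every $\Lambda$.

\textup{1)} For every integer $d\ge2$,
\[
\kappa_\Lambda(d)\le C\,H_\Lambda(d)\qquad\text{and}\qquad\kappa_\Lambda(Cd\log d)\ge c\sqrt{h_\Lambda(d)}.
\]

\textup{2)} Let $\psi:[1,\infty)\to[1,\infty)$ be continuous and increasing, with $\psi(2d)\lesssim\psi(d)$ and $H_\Lambda(d)\lesssim\psi(d)\lesssim d$. Then
\[
L\,\psi(\log L)\,\log\log\psi(\log L)
\]
is a convergence class for $\Lambda$.

\textup{3)} Let $\varphi\ge1$ be nondecreasing, with $\liminf_{d\to\infty}\varphi(2^{Cd\log d})/\sqrt{h_\Lambda(d)}=0$. Then $S^*_\Lambda f=\infty$ almost everywhere for some $f\in L\varphi(L)$.
\end{mt}

Parts 2) and 3) give at once the following.

\begin{cor}
Let $\beta(\Lambda)=\limsup_{d\to\infty}\log h_\Lambda(d)/\log d$. Then
\[
\tfrac12\beta(\Lambda)\le\alpha(\Lambda)\le\beta(\Lambda).
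\]
In particular, $L(\log L)^a$ is a convergence class for every $a>0$ if and only if $h_\Lambda(d)=d^{o(1)}$. Likewise, $L(\log\log L)^a$ is a convergence class for some $a$ if and only if $h_\Lambda(d)\lesssim(\log d)^b$ for some $b$.
\end{cor}

The second theorem shows that omitting a single finite pattern is enough to save a power of the logarithm.

\begin{dfn}
An \emph{$(s,\eta)$-cube} is a family of distinct reals $a_\epsilon$, $\epsilon\in\{0,1\}^s$, such that for some $\theta_0,\dots,\theta_s\in\R$ and all $\epsilon$,
\[
|a_\epsilon-\theta_0-\epsilon_1\theta_1-\dots-\epsilon_s\theta_s|\le\eta\delta .
\]
Here $\delta$, the \emph{gap}, is the least distance between two members of the family. A set is \emph{$s$-cube-free} if, for some $\eta>0$, it contains no $(s,\eta)$-cube.
\end{dfn}

\begin{mt}\label{mt2}
\textup{1)} If $\Lambda$ is $s$-cube-free, $s\ge2$, then
\[
\kappa_\Lambda(d)\lesssim_\Lambda d^{\,1-\frac1{s-1}}\log d,
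\]
and $L(\log L)^{1-\frac1{s-1}}\log\log L\log\log\log L$ is a convergence class for $\Lambda$.

\textup{2)} If $\Lambda$ is not $s$-cube-free for any $s$, and $\varphi(u)=o(\sqrt{\log u/\log\log u})$, then $S_\Lambda^*f=\infty$ almost everywhere for some $f\in L\varphi(L)$.

\textup{3)} For each $\beta\in(0,\frac12]$ there is a $3$-cube-free set $\Lambda$ with
\[
d^\beta\lesssim\kappa_\Lambda(d)\lesssim(d\log d)^\beta\qquad\text{and}\qquad\alpha(\Lambda)=\beta .
\]
\end{mt}

Together with the example $\{4^j\}$, this gives:

\begin{cor}
The critical exponents of the $3$-cube-free sets fill exactly the interval $[0,\frac12]$.
\end{cor}

To our knowledge, these are the first subsequences for which a positive critical exponent has been determined.

\subsection{The main ideas}
\begin{itemize}
\item \emph{Convergence.} On each Calder\'on--Zygmund interval, the large Fourier coefficients of $f$ concentrate near a cube of controlled dimension. This principle is due to Chang \cite{Ch}, and we use an approximate form of Bloom's version \cite{Bl}. So only few large coefficients lie near $\Lambda$. We remove them by a multi-frequency decomposition, an idea from \cite{NOT} that was used for lacunary sums in \cite{DL,DP}. The remainder has small energy on every tree that sees $\Lambda$.
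\item \emph{Divergence.} A random dilation spreads any large separated set over the circle. By aliasing, $\Lambda$ can therefore imitate the frequencies of a counterexample for the full sequence. The counterexample we imitate is a randomized version of Gabdullin's \cite{Ga}. The cube lets us thicken its atoms into Bohr sets of moderate height.
\item \emph{Cubes.} We run the pigeonhole argument of Szemer\'edi's cube lemma \cite{Sz} across scales. A cube of dimension $d$ has only $O(d\log d)$ bits of local patterns, summed over all scales. A large subset must therefore repeat a pattern.
\end{itemize}

\subsection{Remarks}
We do not determine $\alpha(\N)$. For the full sequence, Main Theorem \ref{mt1} returns Antonov's class and does not improve on \cite{OA}. Removing the square root from that theorem, or showing that it is attained for every $\Lambda$, would settle this classical case. Neither \cite{OA} nor \cite{Ga} is used as an ingredient in our proofs.

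Section 2 contains two additive lemmas. Sections 3 and 4 prove the upper bound, Section 5 builds the counterexamples, and Section 6 completes Main Theorem \ref{mt1}. Sections 7--9 prove Main Theorem \ref{mt2}.

\section{Additive preparations}

Let $Q$ be a cube of dimension $d\ge2$. A sum of $k$ elements of $Q-Q$ has the form $\sum_{i=1}^d z_i\theta_i$ with integers $|z_i|\le k$. Hence
\begin{equation}\label{count}
\text{there are at most $(2k+1)^d$ sums of $k$ elements of $Q-Q$.}
\end{equation}

\begin{lem}\label{shells}
The set $Q-Q$ meets $O(d\log d)$ of the shells $[2^t,2^{t+1})$, $t\in\Z$.
\end{lem}

\begin{proof}
Choose an element in every second shell that is met, say $k$ elements in all. Their subset sums are distinct, so $2^k\le(2k+1)^d$.
\end{proof}

\begin{lem}\label{spec}
Let $b$ be supported in an interval of length $1$, with $\|b\|_1\le1$ and $\|b\|_\infty\le2^d$. Let $R\ge1$ and $0<\varepsilon\le1$. If $A\subset\Gamma+[-R,R]$ is $1$-separated and $|\hat b|\ge\varepsilon$ on $A$, then
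\[
|A|\lesssim R\,D\,m_\Gamma(4D),\qquad D=\lceil C_0d/\varepsilon\rceil,
\]
where $C_0$ is an absolute constant.
\end{lem}

\begin{proof}
The set $A$ is finite, and we may assume it is nonempty. Let $\xi_1,\dots,\xi_D$ be independent uniform elements of $A$. Choose unimodular $c_\xi$ so that $F(y)=|A|^{-1}\sum_{\xi\in A}c_\xi e(-\xi y)$ satisfies $\int bF\ge\varepsilon$. Let $\Phi\ge0$ be at least $1$ on the given interval, with $\|\Phi\|_1\lesssim1$ and $\hat\Phi$ supported in $[-\frac12,\frac12]$. By H\"older's inequality,
\[
\varepsilon^{2d}\le2^d\int\Phi|F|^{2d}\lesssim2^d\,\mathbb P\bigl(|\xi_1+\dots+\xi_d-\xi_{d+1}-\dots-\xi_{2d}|\le\tfrac12\bigr).
\]
Let $X$ count the vectors $z\in\{0,\pm1\}^D$ with $|\sum z_i\xi_i|\le\frac12$. If $C_0$ is large, then
\[
\mathbb EX\ge c\binom D{2d}2^{-d}\varepsilon^{2d}\ge c\Bigl(\frac{D\varepsilon}{4d}\Bigr)^{2d}\ge3 .
\]

Call $i$ \emph{dependent} if $\xi_i$ is within $1$ of some $\sum_{l<i}w_l\xi_l$ with $2w_l\in\{-4,\dots,4\}$. If two vectors are counted by $X$, the last index at which they differ is dependent. Thus $X\le3^r$, where $r$ is the number of dependent indices.

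The sums $\sum_{l<i}w_l\xi_l$ lie in a cube of dimension $4D$, with generators $\xi_l/2,\xi_l,2\xi_l,4\xi_l$. Among the points of $A$ within $1$ of this cube, keep every $\lceil3R+1\rceil$-th one and move it into $\Gamma$ by a distance at most $R$. The resulting set satisfies \eqref{mesh} with $\delta=R+1$. So, given the earlier samples, $i$ is dependent with probability at most $p=(3R+2)m_\Gamma(4D)/|A|$. Therefore $3\le\mathbb EX\le(1+2p)^D$, which forces $2pD\ge1$.
\end{proof}

\section{Discretization of the operator}

We use the model of Lacey and Thiele \cite{LT}. A \emph{tile} is a dyadic rectangle $P=I_P\times\omega_P$ of area one. The lower and upper halves of $\omega_P$ are $\omega_P^-$ and $\omega_P^+$, and $c(\cdot)$ denotes the centre of an interval. Fix a Schwartz function $\phi$ with $1_{[-0.09,0.09]}\le\hat\phi\le1_{[-0.1,0.1]}$, and put
\[
\phi_P(x)=|I_P|^{-1/2}e(c(\omega_P^-)x)\,\phi\Bigl(\frac{x-c(I_P)}{|I_P|}\Bigr),\qquad
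A_\xi f=\sum_{P:\ \xi\in\omega_P^+}\langle f,\phi_P\rangle\phi_P .
\]
Let $\Pi_\xi$ be the Fourier projection of $L^2(\R)$ onto $(-\infty,\xi]$. By \cite[\S2]{LT}, a fixed nonzero multiple of $\Pi_\xi$ is a weak limit of averages of operators $U^{-1}A_{\xi'}U$. Here $U$ is a composition of a translation, a modulation and a dilation, and $\xi'$ is the image of $\xi$ under the corresponding affine map. The averaging measures do not depend on $\xi$.

Write $P\le P'$ if $I_P\subseteq I_{P'}$ and $\omega_{P'}\subseteq\omega_P$. A \emph{tree} $T$ is a set of tiles lying below some tile $I_T\times\omega_T$, which need not belong to $T$. It is an \emph{upper tree} if $\omega_T^+\subseteq\omega_P^+$ for all $P\in T$.

Fix a set $E\subset\R$ of finite measure and a measurable $N:\R\to\R$. Let $E_P=E\cap N^{-1}(\omega_P^+)$. For a finite set of tiles $\PP$ and $g\in L^2(\R)$, define
\begin{align*}
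\BB(g,\PP)&=\sum_{P\in\PP}|\langle g,\phi_P\rangle|\,|\langle\phi_P,1_{E_P}\rangle|,\\
\mass(\PP)&=\sup_{P\in\PP}\ \sup_{P'\ge P}\frac1{|I_{P'}|}\int_{E\cap N^{-1}(\omega_{P'})}\Bigl(1+\frac{|x-c(I_{P'})|}{|I_{P'}|}\Bigr)^{-\nu_0}dx,\\
\en(g,\PP)^2&=\sup_{\text{upper trees }T\subseteq\PP}\ \frac1{|I_T|}\sum_{P\in T}|\langle g,\phi_P\rangle|^2,
\end{align*}
where $\nu_0$ is a fixed large integer. The three propositions of \cite[\S3]{LT} are the following.
\begin{itemize}
\item One can halve $\mass(\PP)$ by removing trees with $\sum|I_T|\lesssim|E|/\mass(\PP)$.
\item One can halve $\en(g,\PP)$ by removing trees with $\sum|I_T|\lesssim\|g\|_2^2/\en(g,\PP)^2$.
\item Every tree satisfies $\BB(g,T)\lesssim\en(g,T)\mass(T)|I_T|$.
\end{itemize}

Iterate the first statement. Apart from tiles that contribute nothing, $\PP$ splits into families $\PP_n$, $n\ge0$. Each $\PP_n$ has mass $\lesssim2^{-n}$ and is a union of trees with $\sum|I_T|\lesssim2^n|E|$. For every $g$ we then have
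\begin{equation}\label{two}
\BB(g,\PP_n)\lesssim\en(g,\PP)\,|E|,\qquad
\BB(g,\PP_n)\lesssim2^{-n/2}\|g\|_2|E|^{1/2}.
\end{equation}
The first bound follows from the tree estimate. For the second, split $\PP_n$ further by energy and sum $\sigma2^{-n}\min\{\sigma^{-2}\|g\|_2^2,\,2^n|E|\}$ over dyadic $\sigma$.

We also use the standard bound
\begin{equation}\label{bounded}
\en(g,\PP)\lesssim\|g\|_\infty .
\end{equation}
It follows from Bessel's inequality on an upper tree for $g1_{3I_T}$, and from the decay of $\phi$ for the rest of $g$.

\section{The upper bound}

Let $\mathcal M$ be the uncentred Hardy--Littlewood maximal operator on $\R$.

\begin{prop}\label{upper}
Let $f\in L^1(\R)$ with $\|f\|_\infty\le2^d$, and let $\Omega=\{\mathcal Mf>1\}$. Suppose that $E\cap\Omega=\emptyset$, that $|E|\le\|f\|_1$, and that $N$ takes values in $\Gamma$. Then, for every finite set of tiles $\PP$,
\[
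\BB(f,\PP)\lesssim H_\Gamma(d)\,\|f\|_1 .
\]
\end{prop}

\begin{proof}
We have $|\Omega|\lesssim\|f\|_1$, and $|f|\le1$ almost everywhere off $\Omega$. Write $\rho(y)=\dist(y,\Omega^c)$. Let $J$ run over the maximal dyadic intervals with $101J\subset\Omega$. These intervals partition $\Omega$, and the intervals $3J$ have bounded overlap. Moreover,
\[
\int_J|f|\lesssim|J|,\qquad50|J|\le\rho(y)\lesssim|J|\quad(y\in J).
\]

\smallskip
\noindent\emph{Step 1. Removing the small terms.} We treat the tiles with $5I_P\subset\Omega$ as in \cite{GTT}. Let $5I\subset\Omega$ and $\rho_I=\dist(I,\Omega^c)\ge2|I|$. If $I_P=I$, then $|\langle f,\phi_P\rangle|\lesssim|I|^{-1/2}\rho_I$. The sets $E_P$ with $I_P=I$ are disjoint and avoid $\Omega$, so
\[
\sum_{P:\ I_P=I}|\langle\phi_P,1_{E_P}\rangle|\lesssim|I|^{1/2}(|I|/\rho_I)^3 .
\]
Since $\rho\approx\rho_I$ on $I$, these tiles contribute $\lesssim\sum_I|I|(|I|/\rho_I)^2\lesssim|\Omega|$.

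Tiles with $\omega_P\cap\Gamma=\emptyset$ contribute nothing. So we may assume that every $P\in\PP$ has $5I_P\not\subset\Omega$ and $\omega_P\cap\Gamma\ne\emptyset$. In particular,
\begin{equation}\label{far}
|J|>|I_P|\quad\Longrightarrow\quad\dist(I_P,3J)\ge40|J|.
\end{equation}

\smallskip
\noindent\emph{Step 2. Decomposing $f$.} Fix $j\ge0$ and put $\varepsilon=2^{-j}$. Expand $f1_J$ in a Fourier series on $3J$, with frequencies $\xi_k=k/(3|J|)$ and coefficients $c_{J,k}$. Then $|c_{J,k}|\lesssim1$. Let $\Xi_J=\emptyset$ if $j=0$, and otherwise
\[
\Xi_J=\{k:\ |c_{J,k}|>\varepsilon,\ \ |J|\dist(\xi_k,\Gamma)<1/\varepsilon\}.
\]
Rescale $J$ to unit length and apply Lemma \ref{spec} to each residue class of $k$ modulo $3$. This gives $|\Xi_J|\le M_j$, where $M_0=1$, the sequence $M_j$ is nondecreasing, and
\begin{equation}\label{Mj}
\log M_j\lesssim h_\Gamma(2^{j+j_0}d)
\end{equation}
for an absolute $j_0$. Here we used $h_\Gamma(D)\ge\log D$.

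Let $\chi_J$ be a standard smooth cutoff, equal to $1$ on $J$ and supported in $3J$. Then $f=g+r$, where $r=\sum_Jr_J$ and
\[
g=f1_{\Omega^c}+\sum_J\chi_J\sum_{k\in\Xi_J}c_{J,k}\,e(\xi_k\,\cdot),\qquad
r_J=\chi_J\sum_{k\notin\Xi_J}c_{J,k}\,e(\xi_k\,\cdot).
\]
By Parseval's identity and bounded overlap,
\begin{equation}\label{good}
\|g\|_2^2\lesssim M_j\|f\|_1 .
\end{equation}
For $k\notin\Xi_J$ and any $\xi\in\R$, we have
\[
|c_{J,k}|\lesssim\varepsilon\bigl(1+|J|\dist(\xi_k,\Gamma)\bigr)\le\varepsilon\bigl(1+|J|\dist(\xi,\Gamma)\bigr)\bigl(1+|J||\xi-\xi_k|\bigr).
\]
Integrate by parts three times and sum over $k$. For smooth $\Psi$ we obtain
\begin{equation}\label{key}
\Bigl|\int r_J(x)e(-\xi x)\Psi(x)\,dx\Bigr|\lesssim\varepsilon\bigl(1+|J|\dist(\xi,\Gamma)\bigr)\,|J|\max_{0\le l\le3}|J|^l\|\Psi^{(l)}\|_{L^\infty(3J)} .
\end{equation}

\smallskip
\noindent\emph{Step 3. The remainder has small energy.} We claim that
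\begin{equation}\label{small}
\en(r,\PP)\lesssim\varepsilon .
\end{equation}
Let $T\subseteq\PP$ be an upper tree. Put $\xi=c(\omega_T^+)$ and $\ell=\max_{P\in T}|I_P|$. Then $\dist(\xi,\Gamma)\le1/\ell$. Set
\[
a_J=\frac1{|J|}\int r_J(x)e(-\xi x)\,dx\quad\text{if }|J|\le\ell,\qquad a_J=0\quad\text{otherwise}.
\]
By \eqref{key}, the function $u=e(\xi\,\cdot)\sum_Ja_J1_J$ satisfies $\|u\|_\infty\lesssim\varepsilon$. In view of \eqref{bounded}, it remains to estimate $r-u$.

Take $P\in T$, and let $I=I_P$ and $\Psi=e(\xi\,\cdot)\overline{\phi_P}$. With $w_I(y)=(1+\dist(y,I)/|I|)^{-2}$, we have $|\Psi^{(l)}|\lesssim|I|^{-1/2-l}w_I^5$ for $l\le3$. The contribution of $J$ to $\langle r-u,\phi_P\rangle$ is
\[
\int\bigl(r_J(x)e(-\xi x)-a_J1_J(x)\bigr)\Psi(x)\,dx .
\]
If $|J|\le|I|$, the bracket has integral zero, so we may replace $\Psi$ by $\Psi-\Psi(c(J))$. Then \eqref{key} bounds the contribution by
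\[
C\varepsilon|I|^{-1/2}\,\frac{|J|}{|I|}\int_Jw_I .
\]
If $|J|>|I|$, then \eqref{far} and \eqref{key} bound it by
\[
C\varepsilon|I|^{-1/2}\Bigl(\frac{|J|}{|I|}\Bigr)^4\int_Jw_I^5\lesssim\varepsilon|I|^{-1/2}\,\frac{|I|}{|J|}\int_Jw_I .
\]
Hence $|\langle r-u,\phi_P\rangle|\lesssim\varepsilon|I|^{-1/2}V_I$, where
\[
V_I=\int_\Omega\min\Bigl\{\frac{\rho(y)}{|I|},\frac{|I|}{\rho(y)}\Bigr\}w_I(y)\,dy\lesssim|I| .
\]
The sum of $w_I$ over the dyadic $I\subseteq I_T$ of one length is $\lesssim w_{I_T}$. The minimum is summable over lengths. Each $I$ occurs at most once in $T$, so
\[
\sum_{P\in T}|\langle r-u,\phi_P\rangle|^2\lesssim\varepsilon^2\sum_{I\subseteq I_T}V_I\lesssim\varepsilon^2|I_T| .
\]
This proves \eqref{small}.

\smallskip
\noindent\emph{Step 4. Summing over the masses.} The families $\PP_n$ do not depend on $j$. By \eqref{two}, \eqref{good} and \eqref{small}, for all $n,j\ge0$,
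\[
\BB(f,\PP_n)\lesssim\bigl(2^{-n/2}M_j^{1/2}+2^{-j}\bigr)\|f\|_1 .
\]
Applying \eqref{two} to $f$ itself gives $\BB(f,\PP_n)\lesssim2^{(d-n)/2}\|f\|_1$. Thus $\BB(f,\PP_n)\lesssim2^{-j}\|f\|_1$ whenever $n\ge n_j:=2j+\min\{d,\log M_j\}$. Since $n_0=0$, we conclude from \eqref{Mj} that
\[
\sum_{n\ge0}\BB(f,\PP_n)\lesssim\sum_{j\ge0}2^{-j}n_{j+1}\|f\|_1\lesssim H_\Gamma(d)\|f\|_1 .\qedhere
\]
\end{proof}

\section{Construction of the counterexamples}

For a large integer $B$, set
\[
D=100B^2,\qquad W=4^{D+1},\qquad M=2^B\cdot20BW .
\]
Thus $\log M\approx B^2$. We identify the integers $0\le u<2^B$ with binary words of length $B$, most significant digit first. We write $\|t\|$ for the distance from $t$ to $\Z$.

\subsection{A discrete model}
The next lemma follows the idea of \cite[\S4]{Ga}, with random labels in place of explicit ones.

\begin{lem}\label{hash}
There are integers $0\le z_u\le BW/4$ and numbers $\zeta_v\in[0,1)\cap W^{-1}\Z$, for $0\le u,v<2^B$, such that
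\[
\Bigl|\sum_{u\ne v}\frac{e(-z_u\zeta_v)}{v-u}\Bigr|\ge\frac B4
\]
for at least half of the words $v$. We call these words \emph{good}.
\end{lem}

\begin{proof}
Give each nonempty word $w$ of length at most $B$ an independent uniform label $t(w)\in\{1,\dots,D\}$. Let $\sigma(w)=1$ if $w$ ends in $1$, and $\sigma(w)=-1$ otherwise. Let $F(v)$ consist of the $B$ words obtained by changing the last digit of a nonempty prefix of $v$. Put
\[
z_u=\sum_{w\text{ a nonempty prefix of }u}4^{t(w)},\qquad\zeta_v\equiv\sum_{w\in F(v)}\sigma(w)4^{-t(w)-1}\pmod1 .
\]
For $u\ne v$, exactly one word occurs in both sums, and its sign is $\sgn(u-v)$. In the product of the two sums, a pair $(w,w')$ with $t(w)>t(w')$ contributes an integer. Hence $z_u\zeta_v\equiv\frac14\sgn(u-v)+\varepsilon_{u,v}\pmod1$, where
\[
\mathbb E|\varepsilon_{u,v}|\le\frac{B^2}D\sum_{i\ge0}4^{-i-1}=\frac1{300}.
\]
Let $\lambda_v=\sum_{u\ne v}|u-v|^{-1}\ge B/2$. The sum in the lemma equals $i\lambda_v$, up to an error of mean modulus at most $2\pi\lambda_v/300$. By Markov's inequality, each $v$ is good with probability more than $0.9$.
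\end{proof}

\subsection{Aliasing}

\begin{prop}\label{alias}
Let $0<\tau\le1/(2M)$ and $\gamma\in\R$. Let $b$ be supported in $[0,\tau]$, with $\|b\|_1\le1$ and $\|b\|_\infty\le Y/\tau$. Suppose that for at least $c_02^B$ good words $v$ there is $\nu\in\Lambda+\frac12$ such that
\begin{equation}\label{hit}
\nu\tau\ge1,\qquad|\hat b(\nu)|\ge\tfrac12,\qquad\|\nu\tau-\gamma-\zeta_v\|\le\frac1{BM}.
\end{equation}
Then there is $f$ on $\TT$ with $\|f\|_1\le1$, $\|f\|_\infty\lesssim MY$ and $|\{S^*_\Lambda f>cB\}|\gtrsim c_0$.
\end{prop}

\begin{proof}
Put $k_u=20BWu+z_u<M$ and $\ell=20BW\tau$, so that $2^B\ell=M\tau\le\frac12$. Define
\[
f_0(y)=2^{-B}\sum_ue(\gamma k_u)\,b(y-k_u\tau).
\]
The $u$-th summand is supported in $\ell[u,u+\frac1{10}]$.

Fix $v$ and $\nu=n+\frac12$ as in \eqref{hit}, and let $x\in J_v=\ell[v+\frac14,v+\frac34]$. On the support of the $u$-th summand, $u\neq v$, we have
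\[
\frac1{\sin\pi(x-y)}=\frac1{\pi\ell(v-u)}+O\Bigl(\frac1{\ell(v-u)^2}+1\Bigr).
\]
For $u=v$ the left side is $O(1/\ell)$. The Dirichlet kernel is $\sin(2\pi\nu t)/\sin\pi t$, so
\[
S_nf_0(x)=\frac{e(\nu x)Z_+-e(-\nu x)Z_-+O(1)}{2\pi iM\tau},\qquad
Z_\pm=\hat b(\pm\nu)\sum_{u\ne v}\frac{e(k_u(\gamma\mp\nu\tau))}{v-u}.
\]
By \eqref{hit}, $e(k_u(\gamma-\nu\tau))=e(-z_u\zeta_v)+O(1/B)$. Therefore $|Z_+|\ge B/8-O(1)$.

The numbers $Z_\pm$ do not depend on $x\in J_v$, and $J_v$ contains at least $20$ periods of $e(2\nu x)$. On half of each period, $|e(2\nu x)Z_+-Z_-|\ge|Z_+|$. So $S^*_\Lambda f_0\gtrsim B/(M\tau)$ on a subset of $[0,M\tau]$ of measure $\gtrsim c_0M\tau$.

We now fill the circle with copies of $f_0$, using random signs as in \cite{St}. Let $p=\lfloor1/(M\tau)\rfloor$ and $f=p^{-1}\sum_{l=0}^{p-1}\pm f_0(\cdot-lM\tau)$. A sum with independent random signs is, with probability at least $\frac12$, at least as large in modulus as any prescribed term. So some choice of signs gives the required $f$.
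\end{proof}

\subsection{Passing to divergence}

\begin{lem}\label{div}
Let $\varphi\ge1$ be nondecreasing. Suppose that $\|f_j\|_1\le1$, $\|f_j\|_\infty\le2^{d_j}$ and $|\{S^*_\Lambda f_j>K_j\}|\ge c>0$, where $\varphi(2^{d_j})/K_j\to0$. Then $S^*_\Lambda f=\infty$ almost everywhere for some $f\in L\varphi(L)$.
\end{lem}

\begin{proof}
Pass to a subsequence for which $t_j=j/K_j$ satisfies $t_j\varphi(2^{d_j})\le4^{-j}$. By Calder\'on's lemma \cite[Ch.~XIII, Lemma 1.24]{Zy}, we can translate the $f_j$ so that almost every $x$ lies in infinitely many of the sets $\{S^*_\Lambda f_j>K_j\}$.

Let $f=\sum_{j\ge1}\pm t_jf_j$, with independent random signs. Since $|f|\le\sup_j2^jt_j|f_j|$, we get $\int|f|\varphi(|f|)\le\sum_j2^jt_j\varphi(2^{d_j})<\infty$.

For almost every $x$, there are infinitely many $j$ for which $S^*_\Lambda f(x)>j$ with probability at least $\frac12$. Hence $S^*_\Lambda f(x)=\infty$ with probability at least $\frac12$. By Carleson's theorem each $S^*_\Lambda f_j(x)$ is finite for almost every $x$, so this is a tail event and has probability one. Fubini's theorem completes the proof.
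\end{proof}

\section{Proof of Main Theorem \ref{mt1}}

\subsection{The upper bound in 1)}
The hypotheses of Proposition \ref{upper} and the function $H_\Gamma$ are invariant under translations, modulations and dilations. Averaging as in Section 3 therefore gives
\[
\Bigl|\int_E\Pi_{N(x)}f(x)\,dx\Bigr|\lesssim H_\Gamma(d)\|f\|_1
\]
under the same hypotheses, whenever $N$ has finite range.

Suppose that $|\Pi_{N(x)}f(x)|>t$ on a subset of $\Omega^c$ of measure more than $4\|f\|_1$. Choose $E$ in this subset, of measure $\|f\|_1$, on which the values lie in one quadrant. It follows that $t\lesssim H_\Gamma(d)$. So, for countable $\Gamma$ and $\|f\|_\infty\le2^d$,
\begin{equation}\label{weak}
\bigl|\bigl\{\sup_{\xi\in\Gamma}|\Pi_\xi f|>CH_\Gamma(d)\bigr\}\bigr|\lesssim\|f\|_1 .
\end{equation}

Now let $f$ be periodic, with $\|f\|_{L^1(\TT)}\le1$ and $\|f\|_\infty\le2^d$. Fix a Schwartz function $\Phi$ with $|\Phi|\le1$, with $|\Phi|\gtrsim1$ on $[0,1]$, and with $\hat\Phi$ supported in $[-\frac14,\frac14]$. Then
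\[
\Phi\,S_nf=\Pi_{n+1/2}(\Phi f)-\Pi_{-n-1/2}(\Phi f).
\]
For $\lambda\ge1$, apply \eqref{weak} to $\Phi f/\lambda$ with $\Gamma=\pm(\Lambda+\frac12)$. We obtain
\[
|\{x\in\TT:\ S^*_\Lambda f(x)>CH_\Lambda(d)\lambda\}|\lesssim1/\lambda .
\]
For $\lambda<1$ this is trivial. Thus $\kappa_\Lambda(d)\lesssim H_\Lambda(d)$.

\subsection{The lower bound in 1), and 3)}
Since $\kappa_\Lambda\ge1$, we may assume that $h_\Lambda(d)$ is large. Take $A\subset\Lambda$ of size $m_\Lambda(d)$ satisfying \eqref{mesh}. As $A$ consists of integers, we may take $\delta\ge1$.

Let $B$ be the largest integer with $4M(BM+1)\le|A|$. Then $B\approx\sqrt{h_\Lambda(d)}$. Put $K=BM$ and $\Delta=4M\delta$. Taking every $4M$-th point of $A$, we find a $\Delta$-separated set $A'\subset A\cap[\Delta,\infty)$ with $K$ elements.

Choose $\tau$ uniformly in $[1/\Delta,2/\Delta]$, so that $M\tau\le\frac12$. For distinct $n,n'\in A'$, the number $(n-n')\tau$ is uniform on an interval of length at least $1$. So $\|(n-n')\tau\|\le1/K$ with probability $O(1/K)$. Fix $\tau$ for which this happens for only $O(K)$ pairs.

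By the Cauchy--Schwarz inequality, the points $(n+\frac12)\tau$, $n\in A'$, meet $\gtrsim K$ of the $K$ equal arcs of $\TT$. Averaging over $\gamma\in[0,1)$, we find $\gamma$ such that $\gamma+\zeta_v$ lies in one of those arcs for $\gtrsim2^B$ good words $v$. This gives the first and third conditions in \eqref{hit}.

To construct $b$, cut $\TT^d$ into boxes of side $1/(100d)$. There is a set $G\subset[0,1/(100\Delta)]$, of relative measure at least $(100d)^{-d}$, on which $(\theta_1y,\dots,\theta_dy)$ stays in one box. Let
\[
b(y)=|G|^{-1}e\bigl((\theta_0+\tfrac12)y\bigr)1_G(y).
\]
For $n\in A$, the phase $(n-\theta_0)y$ varies by at most $\frac1{50}$ modulo $1$ on $G$. Hence $|\hat b(n+\frac12)|\ge\frac12$.

Proposition \ref{alias} now applies with $Y=200(100d)^d$ and an absolute $c_0$. Since $\log M\lesssim d$, it gives $f$ with
\[
\|f\|_1\le1,\qquad\|f\|_\infty\le2^{Cd\log d},\qquad\bigl|\bigl\{S^*_\Lambda f>c\sqrt{h_\Lambda(d)}\bigr\}\bigr|\ge c .
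\]
This proves the lower bound in 1). Lemma \ref{div} gives 3).

\subsection{Proof of 2)}
Let $f$ belong to the stated class. Let $f_j$ be its restriction to the set where $2^j\le\psi(\log(2+|f|))<2^{j+1}$. Then $\sum_j2^j\log(j+2)\|f_j\|_1<\infty$.

For large $j$, define $d_j$ by $\psi(d_j)=2^{j+1}$. Then $d_j\gtrsim2^j$ and $\|f_j\|_\infty\le2^{d_j}$. Put $a_j=\|f_j\|_1+2^{-d_j}$. Applying 1) to $f_j/a_j$, we get
\[
\|S^*_\Lambda f_j\|_{1,\infty}\le\kappa_\Lambda(2d_j)\,a_j\lesssim2^ja_j .
\]
Kalton's inequality \cite{Kal} states that $\|\sum_jg_j\|_{1,\infty}\lesssim\sum_j\log(j+2)\|g_j\|_{1,\infty}$. Hence $S^*_\Lambda(\sum_{j>l}f_j)\to0$ in $L^{1,\infty}$ as $l\to\infty$. The functions $\sum_{j\le l}f_j$ are bounded, so their Fourier series converge almost everywhere. It follows that $S_nf\to f$ almost everywhere along $\Lambda$.\qed

\section{The mesh function of a cube-free set}

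\begin{prop}\label{cube}
Let $s\ge2$ and $0<\eta\le1$. If $\Lambda$ contains no $(s,\eta)$-cube, then $h_\Lambda(d)\lesssim_{s,\eta}d^{\,1-\frac1{s-1}}\log d$ for $d\ge2$.
\end{prop}

\begin{proof}
All constants may depend on $s$ and $\eta$. Put $\eta_i=4^{i-s}\eta/2$ for $2\le i\le s$, and fix an integer $K\ge6/\eta_2$.

Let $A\subset\Lambda$ satisfy \eqref{mesh}, and rescale so that $\delta=1$. Thin out $A$ and move its points to nearest points of $Q$. This gives a $K$-separated set $A_0\subset Q$ with $|A_0|\gtrsim|A|$. It contains no $(s,\eta_s)$-cube, since moving the points back would give an $(s,\eta)$-cube in $\Lambda$. After a translation, $A_0\subset[0,2^T)$ for some integer $T\geq1$.

\smallskip
\noindent\emph{Step 1. Cubes of dimension two.} We claim that a subset of $Q$ with no $(2,\eta_2)$-cube has $O(d\log d)$ points. By Lemma \ref{shells}, the distances between its consecutive points fall into $O(d\log d)$ ranges $[\lambda,(1+\eta_2)\lambda)$. If three of these gaps fell into one range, the endpoints of the first and third would form a $(2,\eta_2)$-cube.

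\smallskip
\noindent\emph{Step 2. Blocks of scales.} A \emph{$t$-cell} is a dyadic interval of length $2^t$. For integers $t<t'$, let $\nu(t,t')$ count the $t$-cells that meet $(Q-Q)\cap[-2^{t'},2^{t'}]$. Given $G\ge10$, partition $[0,T)$ greedily, from left to right, into the longest blocks $[t,t')$ with $\nu(t,t')\le2^G$.

We claim that there are $O(1+d\log d/G)$ blocks. Each block except the last has $\nu(t,t'+1)>2^G$, and so $t'-t\ge7$. It provides at least $2^{G-1}$ points of $Q-Q$ that are $2^t$-separated and have modulus at most $2^{t'+1}$. Take every second such block, say $k$ blocks in all, and add one point from each. These sums are distinct, because the largest scale at which two choices differ dominates the smaller ones. By \eqref{count}, $2^{(G-1)k}\le(2k+1)^d$, which proves the claim.

Let $n=d^{1/(s-1)}$, and let $G_i=10n^{i-1}\log d$ for $2\le i<s$. Let $\mathcal P_i$ be the common refinement of the greedy partitions for $G_i,\dots,G_{s-1}$, and let $\mathcal P_s=\{[0,T)\}$. Then
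\begin{equation}\label{blocks}
|\mathcal P_i|\lesssim n^{s-i}\qquad(2\le i\le s).
\end{equation}
For $i<s$, every block of $\mathcal P_i$ has $\nu\le2^{G_i}$.

\smallskip
\noindent\emph{Step 3. Raising the dimension.} For $X=[t,t')\in\mathcal P_i$, let $N_i(X)$ be the largest size of a $K2^t$-separated subset of $A_0$ that lies in one $t'$-cell and contains no $(i,\eta_i)$-cube. We claim that for $2\le i<s$ and $X\in\mathcal P_{i+1}$,
\begin{equation}\label{rec}
\log N_{i+1}(X)\le CG_i+\sum_{X'\in\mathcal P_i,\ X'\subseteq X}\bigl(C+\log N_i(X')\bigr).
\end{equation}
Let $A_1$ attain $N_{i+1}(X)$, and let $\mu(u)$ count the $u$-cells that it meets. Fix $X'=[u,u')$ in the sum. Call a $u'$-cell \emph{crowded} if $A_1$ meets more than $(K+1)N_i(X')$ of its $u$-cells. Such a cell contains an $(i,\eta_i)$-cube $(a_\epsilon)$ of $A_1$ with gap at least $K2^u$. Record the $u$-cells containing the differences $a_\epsilon-a_0$. There are at most $2^{2^iG_i}$ possible records.

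Suppose that two nonadjacent crowded cells have the same record, with cubes $(a_\epsilon)$ and $(a'_\epsilon)$. Let $\delta'$ be the gap of the first cube. The union of the two has gap at least $\delta'-2^{u+1}\ge\delta'/2$. With the additional generator $a'_0-a_0$, its errors are at most $\eta_i\delta'+2^u\le2\eta_i\delta'$. So the union is an $(i+1,\eta_{i+1})$-cube, which is impossible.

Hence there are at most $2\cdot2^{2^iG_i}$ crowded cells. In each of them, $A_1$ meets at most $2\cdot2^{G_i}$ of the $u$-cells. Thus
\[
\mu(u)\le(K+1)N_i(X')\,\mu(u')+2^{CG_i}.
\]
Iterating from $\mu(t')=1$ down to $\mu(t)=|A_1|$ gives \eqref{rec}.

Finally, $|A_0|\le N_s([0,T))$. By Step 1, \eqref{blocks} and \eqref{rec},
\[
\log|A_0|\lesssim\sum_{i=2}^{s-1}|\mathcal P_{i+1}|\,G_i+|\mathcal P_2|\log d\lesssim n^{s-2}\log d .\qedhere
\]
\end{proof}

\section{Construction of the extremal sets}

Fix $\beta\in(0,\frac12]$. Constants in this section may depend on $\beta$. For each large $B$, take $W$, $M$ and $\zeta_v$ from Section 5, and put
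\[
k=\lceil B^{1/\beta-2}\rceil,\qquad q=2^{4kB},\qquad R_j=q^{2(B-j+1)}\quad(1\le j\le B).
\]
A \emph{node of level $j$} is a binary word of length $j-1$, where $1\le j\le B$. Assign integers $r(w)\in[q,2q]$ to the nodes so that distinct sets of at most $k$ nodes have distinct sums. This can be done greedily, since each new value has to avoid at most $(2^{B+1}+1)^{2k}\le q$ numbers. Define
\[
p(v)=\zeta_v+\sum_{j=1}^Bv_j\,r(v_1\dots v_{j-1})\,R_j,\qquad\Lambda_B=\{L_B\,p(v):\ 0<v<2^B\}.
\]
Here $L_B\ge2M$ is a multiple of $W$ that exceeds all elements of the earlier blocks. Let $\Lambda=\bigcup_B\Lambda_B$.

Two words \emph{split at} their longest common prefix. If $v<v'$ split at a node $w$ of level $j$, then
\begin{equation}\label{diff}
|p(v')-p(v)-r(w)R_j|\le5R_j/q .
\end{equation}
This remains true if $p(0)$ is replaced by any number in $[0,1)$. The intervals $R_j[r(w)-6/q,\,r(w)+6/q]$ belonging to distinct nodes are disjoint.

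\begin{lem}\label{free}
The set $\Lambda$ contains no $(3,\frac1{100})$-cube.
\end{lem}

\begin{proof}
Suppose that $(a_\epsilon)$ is such a cube, with gap $\delta$. After relabelling, its generators are positive, so $a_\epsilon$ increases in each coordinate. Parallel edges differ in length by at most $\delta/25$.

Let $\Lambda_B$ be the last block that the cube meets. If two vertices lay in earlier blocks, then by monotonicity a whole edge would lie there. All edges parallel to it would be shorter than $2L_B$. This is impossible for an edge with an endpoint in $\Lambda_B$. So at most one vertex lies in an earlier block, and we regard it as $L_Bp(0)$. After dividing by $L_B$, the vertices correspond to eight distinct words and satisfy \eqref{diff}.

Let $j^*$ be the largest level at which two vertices split. Then $\delta\le3qR_{j^*}\le3R_j/q$ for $j<j^*$. By \eqref{diff}, if one edge splits at a node of level less than $j^*$, then all four parallel edges split at that same node. Call such a direction \emph{coarse}.

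If two directions were not coarse, the four vertices of a face would share their first $j^*-1$ digits. Two of them would share $j^*$ digits, contrary to the choice of $j^*$. So two directions, say $1$ and $2$, are coarse. The node of each is the longest common prefix of all eight words, so the two nodes coincide. The digit of $a_{100}$ following this node is $1$, since $a_{100}$ is the upper end of an edge in direction $1$. It is also $0$, since $a_{100}$ is the lower end of an edge in direction $2$. This is a contradiction.
\end{proof}

\begin{lem}\label{exmesh}
For $d\ge2$ we have $h_\Lambda(d)\lesssim(d\log d)^\beta$.
\end{lem}

\begin{proof}
Let $A\subset\Lambda$ satisfy \eqref{mesh}. At the cost of a constant factor, assume that it is $10\delta$-separated. By Lemma \ref{shells}, its positive differences lie in $O(d\log d)$ shells. So $A$ meets $O(d\log d)$ blocks, and within each block its words split at $O(d\log d)$ levels.

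Losing $O(\log d)$ in $\log|A|$, we may assume that $A\subset\Lambda_B$. Divide by $L_B$, and put $\sigma=\log|A|\le\min\{B,d+2\}$. We may suppose that $\sigma\ge C\log d$ with $C$ large.

Call a level \emph{rich} if words of $A$ split at $2^{\sigma/3}$ or more of its nodes. The other levels together contain at most $2^{\sigma/2}$ splitting nodes. Each level at most doubles the number of prefixes of $A$, so at least $\sigma/2-1$ levels are rich. Choose $t=\lceil\sigma/3\rceil$ rich levels, excluding the last level at which $A$ splits.

For a chosen level $j$ we have $\delta\le3R_j/q$. By \eqref{diff}, each splitting node $w$ of that level gives an element $x_w\in Q-Q$ with
\[
|x_w-r(w)R_j|\le11R_j/q .
\]
Let $k'=\min\{k,d\}$. Select $k'$ splitting nodes at each chosen level, and add the corresponding $x_w$. Different selections give different sums. Indeed, the first level $j$ at which they differ contributes at least $(1-22k/q)R_j$ to the difference. All later levels together contribute $O(kR_j/q)$.

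Since $k'\le d\le2^{\sigma/6}$, the bound \eqref{count} yields
\[
2^{k't\sigma/6}\le(2k't+1)^d,\qquad\text{so}\qquad k'\sigma^2\lesssim d\log d .
\]
If $k'=d$, then $\sigma\lesssim\log d$. Otherwise, $\sigma\le B$ gives $\sigma^{1/\beta}\le k\sigma^2\lesssim d\log d$.
\end{proof}

\section{Proof of Main Theorem \ref{mt2}}

\subsection{Proof of 1)}
Proposition \ref{cube} gives $H_\Lambda(d)\lesssim d^{\,1-1/(s-1)}\log d$. Now apply parts 1) and 2) of Main Theorem \ref{mt1}.

\subsection{Proof of 2)}
For each $d$, the set $\Lambda$ contains a $(d,1)$-cube. Hence $h_\Lambda(d)\ge d$. Apply part 3) of Main Theorem \ref{mt1} to a nondecreasing majorant of $\varphi$ with the same growth condition.

\subsection{Proof of 3)}
Take the set $\Lambda$ of Section 8. It is $3$-cube-free by Lemma \ref{free}. Lemma \ref{exmesh} and Main Theorem \ref{mt1} give $\kappa_\Lambda(d)\lesssim(d\log d)^\beta$ and $\alpha(\Lambda)\le\beta$.

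For the converse, put $\tau=1/L_B$ and $\gamma=\tau/2$. Let $b$ be the $L^1$-normalized indicator of $[0,1/(100\max\Lambda_B)]$. For $v\ne0$, the frequency $\nu=L_Bp(v)+\frac12$ satisfies \eqref{hit}. Proposition \ref{alias} applies with $\log Y\lesssim kB^2\lesssim B^{1/\beta}$. So for every large $B$ there is $f$ with
\[
\|f\|_1\le1,\qquad\log\|f\|_\infty\lesssim B^{1/\beta},\qquad|\{S^*_\Lambda f>cB\}|\ge c .
\]
Thus $\kappa_\Lambda(d)\gtrsim d^\beta$. By Lemma \ref{div}, divergence occurs in $L\varphi(L)$ whenever $\varphi(u)=o((\log u)^\beta)$. In particular, $\alpha(\Lambda)\ge\beta$.\qed

\section{Final remarks}

\noindent1) If $\Lambda$ is a finite union of lacunary sequences, Lemma \ref{shells} gives $m_\Lambda(d)\lesssim d\log d$. Main Theorem \ref{mt1} then recovers the class $L\log\log L\log\log\log\log L$ of \cite{L1,DP}. It extends this class to every $\Lambda$ whose mesh function grows polynomially. Since $\Lambda=\N$ gives Antonov's class, both results are cases of the formula in part 2).

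\smallskip
\noindent2) The factor $\log d$ in the lower bound comes only from the Bohr set $G$. If $A$ has diameter at most $2^d\delta$, an interval can replace $G$, and the factor disappears. This applies, with $|A|\approx2^d$, to every sequence with $n_{j+1}/n_j\to1$. So Gabdullin's range $\varphi(u)=o(\sqrt{\log u})$ of almost everywhere divergence persists along the primes, the squares and $\lfloor2^{\sqrt j}\rfloor$.

\smallskip
\noindent3) Approximate cubes cannot be replaced by exact ones. Consider the union over $s$ of the sets $\{L_s(2^s+i)+\ell_s3^i:\ 0\le i<2^s\}$, where $\ell_1<L_1<\ell_2<L_2<\cdots$ are integers that grow fast enough. Its subset sums are distinct, so it is a Sidon set and contains no exact cube with four distinct vertices. Yet it contains $(s,\eta)$-cubes for all $s$ and $\eta$, so its critical exponent is at least $\frac12$.

\smallskip
\noindent4) We do not know whether the exponent $1-\frac1{s-1}$ is sharp for any $s\ge4$. Sharpness would imply $\alpha(\N)>\frac12$.

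\end{document}
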